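\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\RRd}{\mathbb{R}^d}
\newcommand{\ZZ}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Sp}{\mathcal{S}}
\newcommand{\per}{\mathrm{per}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dt}{\frac{dt}{t}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\Capa}{Cap}
\DeclareMathOperator{\dive}{div}
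\DeclareMathOperator{\supp}{supp}

\title{Conditional Hyperuniformity of Riesz and Coulomb Gases\\ at Every Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the $\beta$-circular Riesz gases on $\RRd$, with potential $|x|^{-s}$, in the whole range $0<s<d$. We determine how accurately the number of points in a domain of size $R$ can be predicted from the configuration outside. In every dimension, at every temperature and for every thermodynamic limit, the optimal mean square error lies between $cR^s$ and $C(R\log R)^s$. Hence, given the exterior, the gas is hyperuniform with the optimal exponent. For the Coulomb gas in dimension $d\ge3$ we find the conditional law itself: it is asymptotically Gaussian, with variance equal to the capacity of the domain divided by $\beta$. The prediction errors of different domains converge jointly to the Gaussian free field. No assumption on correlations or phase transitions is made. Finally, when $d-s$ is not an even integer, either the gas is optimally hyperuniform without conditioning, or its leading fluctuations are determined by the far exterior along a sequence of scales.
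\end{abstract}

{\it key words:} Gibbs point process, number-rigidity, hyperuniformity, capacity, Gaussian free field.

\section*{Introduction}

A Riesz gas is a system of particles repelling each other through $g(x)=|x|^{-s}$ in a neutralizing background; see \cite{Lewin} for a survey. For $s<d$ the potential is not integrable at infinity, and the fluctuations of the number of points are expected to be strongly reduced. Two notions express this. A point process is \emph{number-rigid} \cite{GP} if the number of points in a bounded set can be recovered exactly from the exterior. It is \emph{hyperuniform} if the variance of the number of points in a large ball is negligible compared with the volume.

Number-rigidity holds at all temperatures for the logarithmic gases in dimensions one and two \cite{DHLM,LebleDLR}. Dereudre and Vasseur \cite{DV} introduced the $\beta$-circular Riesz gases for $d-1<s<d$. They constructed one for which, given the exterior, every number of points has positive probability. Thoma \cite{Thoma} proved the absence of rigidity for Coulomb gases ($s=d-2$) in dimension $d\ge3$. These results leave open the size and the shape of the conditional law.

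The conjectured behaviour of the fluctuations is precise: smooth linear statistics at scale $R$ should have variance of order $R^s$, and the Coulomb potential should converge to the Gaussian free field. Such results are known in dimension one \cite{Boursier} and for the planar Coulomb gas \cite{LS,BBNY}, which is also hyperuniform \cite{LebleHU}. For Coulomb gases in higher dimension, the central limit theorem of \cite{Serfaty} is conditional on the absence of a phase transition and on an accurate expansion of the free energy. For $d-2<s<d$, the one of \cite{PS} requires small exponents. Hyperuniformity for $d-1<s<d$ is raised as a question in \cite[Remark 1.15]{DV}. The usual obstacle is that the equations for linear statistics contain a quadratic term, the anisotropy, which depends on the unknown microscopic structure of the gas.

We show that this obstacle disappears once the exterior is given. Our first result, Theorem~\ref{T:main}, states that the mean conditional variance of the number of points in a domain of size $R$ is $R^s$ up to a logarithm, for all $d\ge1$, $0<s<d$ and $\beta>0$. In the Coulomb case, Theorem~\ref{T:local} is a local central limit theorem for the conditional law. Its variance is the temperature times the capacity, the value that Jancovici \cite{Janco} derived for a conductor by assuming macroscopic electrostatics. Theorem~\ref{T:GFF} identifies the joint limit of the prediction errors as a Gaussian free field. These theorems apply to the three-dimensional one-component plasma whether it is a fluid or a crystal, and also at a transition point. Theorem~\ref{T:dichotomy} concerns the unconditional fluctuations: if $d-s$ is not an even integer, they can exceed the conjectured order only by being asymptotically determined from far away. We do not exclude this alternative, so the hyperuniformity question of \cite{DV} is not settled in its unconditional form.

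The main idea is to use the exterior particles as an electrometer. A smooth weighted sum of the forces acting on them has a small variance, because they are in thermal equilibrium. Given the exterior, this sum is a \emph{linear} statistic of the interior points, since its quadratic part is known. We then choose the weights, depending on the exterior, so that this statistic counts the points. In the other direction, inserting one particle gives an information inequality of Cram\'er--Rao type. In the Coulomb case the two bounds agree, and equality forces a Gaussian law.

Several ingredients come from earlier work. The variance identity for the forces is the one behind Mermin's inequality \cite{Mermin,Baus} and the loop equations. The $L^1$ bound on the potential through ratios of partition functions is an idea of \cite{DV}. Lower bounds on variances by insertion go back to Ginibre \cite{Ginibre}, see also \cite{DF}, and our computation is a canonical version of the formula for the variance of innovations \cite{BMP}. Local laws for confined gases with $s\ge d-2$ are proved in \cite{AS,PS}. We need a weaker one on the torus for all $s$, and prove it by an induction on scales as they do. Lemma~\ref{L:Runge} is a form of the fractional Runge property \cite{DSV}.

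Section 1 contains the definitions and the statements. Section 2 contains the proofs.

\tableofcontents

\section{Model and Results}
\setcounter{subsection}{-1}
\subsection{Notations}

Throughout, $d\ge1$, $0<s<d$ and $\beta>0$ are fixed, and $m=2d+1$. We write $B_r$ for the open ball of radius $r$ and $\Lambda_n$ for the cube of volume $n$, both centred at $0$. The cube is also viewed as a torus, and $\varphi^\per=\sum_{u\in\ZZ^d}\varphi(\cdot+n^{1/d}u)$. The Fourier transform is $\hat\varphi(k)=\int\varphi(x)e^{-ik\cdot x}dx$.

A configuration $\gamma$ is identified with its counting measure. For a Borel set $\Omega$, we denote by $\gamma_\Omega$ the restriction of $\gamma$ to $\Omega$, by $N_\Omega$ its number of points and by $\F_\Omega$ the $\sigma$-algebra it generates. For an integrable random variable $X$ we set
\[
[X]_\Omega=X-E(X\mid\F_{\Omega^c}).
\]
Linear statistics at scale $L$ are normalized as
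\[
X_{\Omega,L}(f)=L^{-s/2}\sum_{x\in\gamma_\Omega}f(x/L).
\]
The constants $c,C>0$ may depend on $d,s,\beta$ and on the sets and functions fixed in a statement. Unless otherwise stated, they do not depend on $n$, $L$ or $R$.

\subsection{$\beta$-Circular Riesz gases}

With $G_t(x)=\frac{2}{\Gamma(s/2)}t^{-s}e^{-|x|^2/t^2}$ we have $g=\int_0^\infty G_t\dt$. The periodic potential and the energy are
\[
g_n=\int_0^\infty G_{t,n}\dt,\qquad G_{t,n}=G_t^\per-\frac1n\int G_t,\qquad H_n(\gamma)=\sum_{\{x,y\}\subset\gamma}g_n(x-y).
\]
Thus $g_n$ has mean zero, and its Fourier coefficient at $k\in2\pi n^{-1/d}\ZZ^d\setminus\{0\}$ is $\hat g(k)/n$, where $\hat g(k)=c|k|^{s-d}$. For $s>d-1$ it is the potential of \cite{DV}. Let $\P_{n,N}$ be the law of $N$ points on the torus given by
\[
\frac1{Z_{n,N}}\,e^{-\beta H_n(\{x_1,\dots,x_N\})}\prod_{i=1}^N\frac{dx_i}n .
\]
We write $\P_n=\P_{n,n}$, and $E_n$ for the corresponding expectation.

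\begin{defin}
A \emph{$\beta$-circular Riesz gas} is a point process $\P$ such that, along some subsequence, $E_n(\Psi)\to E_\P(\Psi)$ for every bounded measurable local function $\Psi$.
\end{defin}

Such processes exist and are stationary. Indeed the proof of \cite[Proposition 1.5]{DV} only uses the invariance of $\P_n$ under torus translations and a bound $Cn$ on its relative entropy, which we check in Section~\ref{S:energy}. From now on $\P$ is \emph{any} $\beta$-circular Riesz gas, and $E$, $\Var$ and $\|\cdot\|_2$ refer to $\P$.

\subsection{Conditional hyperuniformity}

\begin{defin}
The \emph{prediction error} of a bounded Borel set $\Delta$ is
\[
\Err_\Delta=N_\Delta-E(N_\Delta\mid\F_{\Delta^c}).
\]
\end{defin}

The number $E(\Err_\Delta^2)=E\Var(N_\Delta\mid\F_{\Delta^c})$ is the smallest mean square error among all predictors of $N_\Delta$ from the exterior, linear or not. Number-rigidity means that it always vanishes.

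Let $\En(w)=\iint g(x-y)w(x)w(y)\,dxdy$. For a nonempty bounded open set $\Delta$ and $f\in C^\infty(\RRd)$, define
\begin{equation}\label{E:cap}
\Capa(\Delta,f)=\sup_{w\in C_c^\infty(\Delta)}\Big(2\int wf-\En(w)\Big)=\sup_{w\in C_c^\infty(\Delta)\setminus\{0\}}\frac{(\int wf)^2}{\En(w)} .
\end{equation}
This is finite, by the Cauchy--Schwarz inequality in Fourier variables after a cutoff of $f$. It is positive unless $f=0$ on $\Delta$. The \emph{capacity} of $\Delta$ is $\Capa(\Delta)=\Capa(\Delta,1)$.

\begin{thm}\label{T:main}
Let $d\ge1$, $0<s<d$ and $\beta>0$. For every $\beta$-circular Riesz gas and every nonempty bounded open set $\Delta$, as $R\to\infty$,
\[
\Big(\frac{\Capa(\Delta)}\beta+o(1)\Big)R^s\ \le\ E\Var\big(N_{R\Delta}\mid\F_{(R\Delta)^c}\big)\ \le\ C\,(R\log R)^s .
\]
\end{thm}

\begin{rem}
The upper bound is $o(R^d)$ in the whole range, and
\[
\Var(N_{R\Delta})=\Var\big(E(N_{R\Delta}\mid\F_{(R\Delta)^c})\big)+R^{s+o(1)} .
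\]
In particular, the boundary fluctuations of variance $R^{d-1}$, which are expected to dominate when $s<d-1$, can be read from the exterior. The lower bound excludes number-rigidity. We do not know whether the logarithm can always be removed.
\end{rem}

\subsection{The Coulomb gas}

Let $d\ge3$ and $s=d-2$. Then $\Capa$ is the Newtonian capacity, and $\Capa(B_1)=1$. For a bounded open set $\Delta$ with Lipschitz boundary, let $\mu_\Delta$ be its equilibrium measure, normalized by $g*\mu_\Delta=1$ on $\Delta$.

\begin{thm}\label{T:local}
Let $d\ge3$, $s=d-2$ and $\beta>0$. Let $\Delta$ be a nonempty bounded open set with Lipschitz boundary, and set
\[
M_R=E(N_{R\Delta}\mid\F_{(R\Delta)^c}),\qquad \sigma_R^2=\frac{\Capa(\Delta)}\beta R^{d-2}.
\]
Then, as $R\to\infty$, we have $E(\Err_{R\Delta}^2)\sim\sigma_R^2$ and
\[
E\sum_{k\in\ZZ}\left|\P\big(N_{R\Delta}=k\mid\F_{(R\Delta)^c}\big)-\frac{e^{-(k-M_R)^2/(2\sigma_R^2)}}{\sqrt{2\pi}\,\sigma_R}\right|\longrightarrow0 .
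\]
\end{thm}

For a ball of radius $R$ in $\RR^3$, the conditional variance is therefore asymptotic to $R/\beta$. Let $h$ be the Gaussian free field on $\RRd$, that is, the centred Gaussian field with covariance $g(x-y)$.

\begin{thm}\label{T:GFF}
Let $d\ge3$, $s=d-2$ and $\beta>0$. For any nonempty bounded open sets $\Delta_1,\dots,\Delta_p$ with Lipschitz boundary, not necessarily disjoint,
\[
\sqrt\beta\,R^{1-d/2}\big(\Err_{R\Delta_1},\dots,\Err_{R\Delta_p}\big)\longrightarrow\big(h(\mu_{\Delta_1}),\dots,h(\mu_{\Delta_p})\big)
\]
in law as $R\to\infty$.
\end{thm}

For a ball of radius $r$, the variable $h(\mu_\Delta)$ is $r^{d-2}$ times the average of $h$ on the boundary sphere. These averages determine the whole field.

\subsection{Fluctuations without conditioning}

Write $\gamma(f_R)=\sum_{x\in\gamma}f(x/R)$. The next result covers in particular all $d-2<s<d$.

\begin{thm}\label{T:dichotomy}
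Assume that $d-s$ is not an even integer. Then exactly one of the following holds.
\begin{enumerate}
\item $\Var\gamma(f_R)=O(R^s)$ for every $f\in C_c^\infty(\RRd)$.
\item There exist a nonzero $f\in C_c^\infty(B_1)$ and $R_j\to\infty$ such that, for every $K\ge1$,
\[
\frac{E\Var\big(\gamma(f_{R_j})\mid\F_{B_{KR_j}^c}\big)}{\Var\gamma(f_{R_j})}\longrightarrow0 .
\]
\end{enumerate}
In case (i) the gas is hyperuniform. More precisely, $\Var N_{B_R}$ is of exact order $R^s$ if $s>d-1$, is $O(R^{d-1}\log R)$ if $s=d-1$, and is $O(R^{d-1})$ if $s<d-1$.
\end{thm}

Thus (i) holds as soon as, for one value of $K$, the maximal correlation between $\F_{B_R}$ and $\F_{B_{KR}^c}$ stays bounded away from $1$. No decay is needed.

\section{Proofs}

Sections \ref{S:energy} and \ref{S:locallaw} give a priori estimates. The two main steps are Propositions \ref{P:force} and \ref{P:insertion}, from which the theorems are deduced in the last three sections.

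\subsection{Energy and potential}\label{S:energy}

The Fourier series of $G_{t,n}$ and the scaling $g_n=n^{-s/d}g_1(n^{-1/d}\,\cdot)$ give
\begin{equation}\label{E:gn}
|\partial^\alpha G_{t,n}|\le C_\alpha t^{-s-|\alpha|},\qquad |g_n-g|\le Cn^{-s/d}\quad\text{on }\Lambda_n .
\end{equation}
For a configuration $\gamma=\{x_1,\dots,x_N\}$ on the torus, let
\[
\phi(x,\gamma)=\sum_jg_n(x-x_j),\qquad \phi^!(x_i)=\phi(x_i,\gamma\setminus x_i),\qquad \hat\gamma(k)=\sum_je^{-ik\cdot x_j}.
\]
The spectral measure of $\P_n$ is $\Sp_n=n^{-2}\sum_{k\ne0}E_n|\hat\gamma(k)|^2\delta_k$, the sum being over the dual lattice.

\begin{lem}\label{L:energy}
For $n\ge3$ the following bounds hold.
\begin{enumerate}
\item $1\le Z_{n,N+1}/Z_{n,N}\le C$ for $1\le N\le n$.
\item $E_ne^{-\beta\phi(0,\gamma)}+E_ne^{\beta\phi^!(x_1)}\le C$ and $E_n|\phi(0,\gamma)|+E_n|\phi^!(x_1)|\le C$.
\item $E_n\sum_{i\ne j}\int_0^1G_t^\per(x_i-x_j)\dt\le Cn$.
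\item $\int(1+t|k|)^{-d-1}\Sp_n(dk)\le Ct^{s-d}$ for $t\ge1/2$.
\end{enumerate}
\end{lem}

\begin{proof}
For $N\le n+1$ points, splitting the integral in $t$ at $1$ gives
\begin{equation}\label{E:split}
H_n=\sum_{i<j}\int_0^1G_t^\per(x_i-x_j)\dt+\frac1{2n}\int_1^\infty\sum_{k\ne0}\hat G_t(k)|\hat\gamma(k)|^2\dt-c_{n,N},
\end{equation}
where $c_{n,N}\le CN$ by \eqref{E:gn}. The first two terms are nonnegative, so $H_n\ge-CN$. By symmetry, $\phi^!(x_1)$ has mean at least $-C$ under $\P_{n,N}$. By translation invariance, $\phi(0,\gamma)$ has mean zero. Moreover
\[
\frac{Z_{n,N+1}}{Z_{n,N}}=E_{\P_{n,N}}e^{-\beta\phi(0,\gamma)},\qquad\frac{Z_{n,N}}{Z_{n,N+1}}=E_{\P_{n,N+1}}e^{\beta\phi^!(x_1)} .
\]
Jensen's inequality gives (i), and hence the exponential moments in (ii). Together with the bounds on the means, these give the first moments.

The relative entropy of $\P_n$ with respect to $n$ uniform points is $-\beta E_nH_n-\log Z_{n,n}$, and $Z_{n,n}\ge1$. So this entropy is at most $Cn$, and $E_nH_n\le0$. Now \eqref{E:split} gives (iii), as well as $\Sp_n(B_r)\le Cr^{d-s}$ for $r\le1$.

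Take a Schwartz function $\psi\ge0$ with $\hat\psi(0)=1$ and $\supp\hat\psi\subset B_1$. For the periodized configuration we have $|\gamma(\psi e^{i\xi\cdot})|\le\gamma(\psi)$. Therefore $\int|\hat\psi(k-\xi)|^2\Sp_n(dk)\le1+\Sp_n(B_1)$ for every $\xi$. It follows that $\Sp_n(B_r)\le Cr^d$ for $r\ge1$, and (iv) is obtained by summing over dyadic shells.
\end{proof}

\subsection{A local law}\label{S:locallaw}

In this section configurations on the torus are extended periodically. We set $a=(d-s)/2$ and
\[
\rho=\gamma-dx,\qquad\gamma_L=L^{-d}\sum_{x\in\gamma}\delta_{x/L},\qquad\rho_L=\gamma_L-dx .
\]
Given $\chi\in C_c^\infty(\RRd)$, define
\[
\Theta_L=\sup\{|\rho_L(\chi\varphi)|:\|\varphi\|_{C^m}\le1\}.
\]
This variable depends only on the points in $L\supp\chi$.

\begin{prop}\label{P:locallaw}
For $L\ge1$ and $p\ge1$,
\[
\P_n(\Theta_L>CL^{-a})\le Ce^{-cL^a},\qquad E_nN_{B_L}^p\le C_pL^{dp},\qquad E_n\Theta_L^2\le CL^{-2a}.
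\]
The same bounds hold under $\P$.
\end{prop}

\begin{proof}
Write $\phi=\phi(\cdot,\gamma)=\int_0^\infty\phi_t\dt$, where $\phi_t=G_t*\rho$. Let $\mathcal L$ be the Fourier multiplier $1/\hat g$. Its kernel is homogeneous of degree $s-2d$, so $|\mathcal L\varphi|\le C(1+|x|)^{s-2d}$ for $\varphi$ in a bounded subset of the Schwartz space. If $\varphi$ is supported in a fixed ball, a bound in $C^m$ is enough. Since $\rho=\mathcal L\phi$, such functions satisfy
\begin{equation}\label{E:linear}
\Big|t^{-d}\rho\Big(\varphi\Big(\frac{\cdot-x}t\Big)\Big)\Big|\le Ct^{s-d}\,(p_t*|\phi|)(x),\qquad p_t(x)=t^{-d}\Big(1+\frac{|x|}t\Big)^{s-2d}.
\end{equation}

Let $\omega_L(x)=L^{-d}\exp(-\sqrt{1+|x/L|^2})$ and $Q(L)=\int\omega_L|\phi|$. Let $\mathcal G_{L_0}$ be the event that, for all $L\in\{L_0,2L_0,4L_0,\dots\}$,
\[
\int\omega_L(\phi^!-L^a)_+\,d\gamma+\int\omega_L(-\phi-L^a)_+\,dx\le1 .
\]
By Lemma~\ref{L:energy}(ii) and translation invariance, $\P_n(\mathcal G_{L_0}^c)\le Ce^{-cL_0^a}$. We claim that, for a suitable $C_0$ and all large $L_0$, on this event
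\begin{equation}\label{E:claim}
Q(L)\le C_0L^a\qquad\text{for all }L\in\{L_0,2L_0,4L_0,\dots\}.
\end{equation}

Since $\phi$ is periodic, \eqref{E:claim} holds for $L$ large enough. We assume it for $2L,4L,\dots$ and prove it for $L$. Put $\bar Q=C_0L^a$ and $\ell=\delta L$, with $\delta<1/2$ to be chosen. Below, $C$ does not depend on $C_0$ or $\delta$, and we take $L_0\ge\max(1/\delta,C_0^{1/a})$.

The induction hypothesis gives $\int_{B_r}|\phi|\le CC_0r^{d+a}$ for $r\ge L$, hence $\int p_L|\phi|\le C\bar Q$. As $\omega_L*p_t\le Cp_L$ for $t\le L$, we deduce
\begin{equation}\label{E:pt}
\begin{aligned}
\int\omega_L\,(p_t*|\phi|)&\le C\bar Q&&\text{for }t\le L,\\
(p_t*|\phi|)(x)&\le C_\delta\bar Q\,(1+|x|/L)^{2d}&&\text{for }\ell\le t\le L .
\end{aligned}
\end{equation}
In particular $\gamma(\omega_L)\le C$, by \eqref{E:linear}. We now bound from below
\begin{equation}\label{E:identity}
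\int\omega_L\phi^!\,d\gamma-\int\omega_L\phi\,dx=\int_0^\infty\Big(\rho(\omega_L\phi_t)-G_{t,n}(0)\gamma(\omega_L)\Big)\dt .
\end{equation}

\emph{Scales $t\le1$.} At each particle we have $\phi_t-G_{t,n}(0)\ge-\int G_t=-Ct^{d-s}$. Moreover $\int\omega_L\phi_t\le\gamma(\omega_L*G_t)\le Ct^{d-s}$. These scales contribute at least $-C$. By \eqref{E:gn}, so does the term containing $G_{t,n}(0)$ for $t\ge1$.

\emph{Scales $1\le t\le\ell$.} Write $G_t=c\,t^{d-s}k_t*k_t$ with $k_t=t^{-d}e^{-2|x|^2/t^2}$, and let $e_t=t^{d-s}\int\omega_L(k_t*\rho)^2$. Since $|\omega_L(y)-\omega_L(x)|k_t(x-y)\le C\frac tL\omega_L(x)k_{2t}(x-y)$,
\[
|k_t*(\omega_L\rho)-\omega_L\,(k_t*\rho)|\le C\tfrac tL\,\omega_L\,(1+|k_{2t}*\rho|).
\]
With \eqref{E:linear} and \eqref{E:pt}, this gives
\[
\rho(\omega_L\phi_t)=c\,t^{d-s}\int\big(k_t*(\omega_L\rho)\big)(k_t*\rho)\ge c\,e_t-C\tfrac tL(\bar Q+e_t+e_{2t}).
\]
For $\delta$ small, after integration the positive term absorbs the terms $e_t$ and $e_{2t}$, except for the scales in $[\ell,2\ell]$. There $e_t\le C_\delta L^{s-d}\bar Q^2$, again by \eqref{E:linear} and \eqref{E:pt}. The contribution is at least $-C\delta\bar Q-C_\delta L^{s-d}\bar Q^2$.

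\emph{Scales $t\ge\ell$.} We have $\phi_{>\ell}:=\int_\ell^\infty\phi_t\dt=\ell^{-d}\vartheta(\cdot/\ell)*\phi$, where
\[
\hat\vartheta=\frac1{\hat g}\int_1^\infty\hat G_t\dt=1-\frac1{\hat g}\int_0^1\hat G_t\dt .
\]
Using the first expression away from $0$ and the second near $0$, we see that $\vartheta=\varphi_1+\mathcal L\varphi_2$ with $\varphi_1,\varphi_2$ Schwartz. So $\vartheta$ and each of its derivatives are $O(p_1)$. By \eqref{E:pt}, $\omega_L\phi_{>\ell}=\bar QL^{-d}\varphi(\cdot/L)$, where the Schwartz seminorms of $\varphi$ are bounded in terms of $\delta$. Hence $|\rho(\omega_L\phi_{>\ell})|\le C_\delta L^{s-d}\bar Q^2$.

On $\mathcal G_{L_0}$, the left side of \eqref{E:identity} is at most $CL^a-Q(L)$. Therefore
\[
Q(L)\le CL^a+C\delta\bar Q+C_\delta C_0L^{-a}\bar Q .
\]
We choose $\delta$ small, then $C_0$ large, then $L_0$ large. The right side is then at most $\bar Q$, and \eqref{E:claim} is proved.

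By \eqref{E:claim} and \eqref{E:linear}, $\Theta_{L_0}\le CL_0^{-a}$ on $\mathcal G_{L_0}$. This is the first bound. It gives $\P_n(N_{B_L}>Cr^d)\le Ce^{-cr^a}$ for all $r\ge L$, hence the second. The third follows since $\Theta_L\le C(1+L^{-d}N_{B_{CL}})$. All these variables are local, so the bounds pass to $\P$.
\end{proof}

\subsection{Measuring the interior from the exterior}

\begin{prop}\label{P:force}
For $V\in C_c^\infty(\RRd,\RRd)$ and $L\ge2$ there exists $W_L(V)\in L^2(\P)$, linear in $V$, with the following properties.
\begin{enumerate}
\item We have
\[
\|W_L(V)\|_2^2\le\beta^{-1}\En(\dive V)+C\|V\|_{C^m}^2L^{s-d}\log L,
\]
where $C$ depends on $V$ only through a ball containing its support.
\item Let $f=g*\dive V$, and let $K$ be a compact set disjoint from $\supp V$. Then, uniformly over Borel sets $\Omega\subset LK$,
\[
\big\|[X_{\Omega,L}(f)]_\Omega-[W_L(V)]_\Omega\big\|_2\longrightarrow0\qquad\text{as }L\to\infty .
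\]
\end{enumerate}
\end{prop}

The proof occupies the next three sections.

\subsubsection{Variance of the forces in finite volume}

Let $n$ be large, and view $V_L=V(\cdot/L)$ as a field on the torus. Define
\[
\Sigma=\sum_i\big(\beta V_L(x_i)\cdot\nabla_iH_n-\dive V_L(x_i)\big).
\]

\begin{lem}\label{L:born}
We have
\[
\limsup_{n\to\infty}E_n\Sigma^2\le\beta L^{2d-2-s}\En(\dive V)+C\|V\|_{C^m}^2L^{d-2}\log L .
\]
\end{lem}

\begin{proof}
We may assume $\|V\|_{C^m}=1$. The density of $\P_n$ vanishes to infinite order on the diagonals. Integration by parts therefore gives $E_n(\Sigma\Psi)=E_n\sum_iV_L(x_i)\cdot\nabla_i\Psi$, and we take $\Psi=\Sigma$. The term containing $(V_L\cdot\nabla)V_L$ has mean zero, by a second integration by parts and because the intensity is $1$. What remains is
\[
E_n\Sigma^2=\frac\beta2E_n\sum_{i\ne j}\nabla^2g_n(x_i-x_j):\big(V_L(x_i)-V_L(x_j)\big)^{\otimes2}+\int(\dive V_L)^2 .
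\]
The last term is $O(L^{d-2})$. Introduce the periodic functions
\[
\Gamma(z)=\int_{\Lambda_n}\big(V_L(x+z)-V_L(x)\big)^{\otimes2}dx,\qquad K_t=\Gamma:\nabla^2G_{t,n}.
\]
By translation invariance, the first term equals $\frac\beta2\int_0^\infty I_t\dt$, where
\[
I_t=\frac1nE_n\sum_{i\ne j}K_t(x_i-x_j)=\int_{\Lambda_n}K_t+\int\tilde K_t\,d\Sp_n,\qquad\tilde K_t(k)=\int_{\Lambda_n}K_te^{-ik\cdot z}dz .
\]
Here we used $K_t(0)=0$. On $\Lambda_n$, the matrix $\Gamma$ is the symmetric part of $2A(0)-2A$, where $A(z)=\int V_L(x+z)\otimes V_L(x)\,dx$ is supported in $B_{CL}$. Hence
\[
\frac12\int_{\Lambda_n}K_t=\iint G_{t,n}(x-y)\dive V_L(x)\dive V_L(y)\,dxdy .
\]
By \eqref{E:gn}, the integral of this quantity against $dt/t$ tends to $L^{2d-2-s}\En(\dive V)$ as $n\to\infty$.

It remains to bound $I_t-\int_{\Lambda_n}K_t$. Note that $|\Gamma(z)|\le CL^{d-2}|z|^2$, that $|\partial^\alpha\Gamma|\le CL^{d-|\alpha|}$ for $|\alpha|\le m$, and that $K_t=(\Gamma:\nabla^2G_t)^\per$.

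For $t\le1/2$ we have $|K_t|\le CL^{d-2}G_{2t}^\per$. By Lemma~\ref{L:energy}(iii), these scales contribute $O(L^{d-2})$.

For $1/2\le t\le L$ we have $\Gamma:\nabla^2G_t=L^{d-2}t^{-s}\varphi(\cdot/t)$, where the derivatives of $\varphi$ up to order $d+1$ are bounded in $L^1$. So $|\tilde K_t(k)|\le CL^{d-2}t^{d-s}(1+t|k|)^{-d-1}$. By Lemma~\ref{L:energy}(iv), these scales contribute $O(L^{d-2}\log L)$.

For $t\ge L$ we treat the terms $A(0)$ and $A$ separately, using \eqref{E:gn} for the second:
\[
|\tilde K_t(k)|\le CL^dt^{d-s-2}(1+t|k|)^{-d-1}+CL^{2d}t^{-s-2}(1+L|k|)^{-d-1}.
\]
Thus $\int|\tilde K_t|\,d\Sp_n\le CL^dt^{-2}$, and these scales contribute $O(L^{d-2})$.
\end{proof}

\subsubsection{Construction of $W_L(V)$}

We approximate $\Sigma$ by local functions. Let $\hat\psi\in C_c^\infty$ be real, even and equal to $1$ near $0$, and let $\psi_r=r^{-d}\psi(\cdot/r)$. The Fourier transform of $g-g*\psi_r$ is a smooth symbol. So this function decreases rapidly at infinity with all its derivatives, and its periodization is $g_n-g_n*\psi_r$. By a smooth even cutoff far away, write $g-g*\psi_r=g^{(r)}+q_r$, where $g^{(r)}$ has compact support, $q_r=0$ on $B_r$, and
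\[
\int\sup_{|y|\le r}|\nabla q_r(y-x)|\,dx\le\frac1r .
\]
The same bound holds for $\psi_r$, up to a constant. Define the local function
\[
\Sigma^{(r)}=\sum_{y\in\gamma}\Big(\beta V_L(y)\cdot\sum_{x\in\gamma\setminus y}\nabla g^{(r)}(y-x)-\dive V_L(y)\Big).
\]
The gradients of $q_r^\per$ and $g_n*\psi_r$ vanish at $0$. Hence, for $r$ and then $n$ large,
\[
|\Sigma-\Sigma^{(r)}|\le CN_{\supp V_L}\sup_{|y|\le r}\Big|\sum_j\nabla q_r^\per(y-x_j)+\big(\nabla\psi_r*\phi(\cdot,\gamma)\big)(y)\Big| .
\]
By Lemma~\ref{L:energy}(ii), the supremum has mean at most $C/r$. Thus $\limsup_nE_n(|\Sigma-\Sigma^{(r)}|\wedge1)$ tends to $0$ as $r\to\infty$.

By local convergence, $(\Sigma^{(r)})_r$ is Cauchy in $\P$-probability. Its limit $\Sigma_\infty$ is linear in $V$ and satisfies $E(\Sigma_\infty^2\wedge M)\le\limsup_nE_n\Sigma^2$ for every $M$. We set
\[
W_L(V)=-\beta^{-1}L^{1+s/2-d}\,\Sigma_\infty .
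\]
Part (i) of Proposition~\ref{P:force} follows from Lemma~\ref{L:born}.

Let now $\Omega\subset LK$. For a field $U$ with compact support disjoint from $K$, let
\[
T(U)=L^{-d-s/2}\sum_{x\in\gamma_\Omega}\sum_{y\in\gamma\setminus\gamma_\Omega}U(y/L)\cdot\nabla g\Big(\frac{y-x}L\Big).
\]
In the sum $\Sigma^{(r)}$ associated with $U$, all the points $y$ lie outside $\Omega$. So only the terms with $x\in\gamma_\Omega$ depend on $\gamma_\Omega$. Since $\nabla g^{(r)}\to\nabla g$ away from $0$, the variable $W_L(U)+T(U)$ is $\F_{\Omega^c}$-measurable up to a null set. In other words,
\begin{equation}\label{E:WT}
[W_L(U)]_\Omega=-[T(U)]_\Omega .
\end{equation}

\subsubsection{Correction of the weights}

If the sum over $y$ in $T(V)$ is replaced by an integral, we get exactly $-X_{\Omega,L}(f)$. The error in this replacement is too large, because it is summed over up to about $L^d$ points $x$. We remove it by modifying the weights.

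Take $\chi\in C_c^\infty(\RRd\setminus K)$ equal to $1$ on $\supp V$, and let $\nu=\chi\rho_L$. Let $\mathcal G=\{\Theta_L\le CL^{-a}\}$, which belongs to $\F_{\Omega^c}$. Both $X_{\Omega,L}(f)$ and $T(V)$ are bounded by $C(1+N_{B_{CL}})^2$. By Proposition~\ref{P:locallaw} and \eqref{E:WT}, it is therefore enough to prove
\begin{equation}\label{E:goal}
\big\|1_{\mathcal G}\,[X_{\Omega,L}(f)+T(V)]_\Omega\big\|_2\longrightarrow0 .
\end{equation}

Define $\eps$ by $\eps^{d+3m}=L^{-a/2}$, and fix an integer $q$ such that $\eps^q\le L^{-d}$. Let $\zeta\in C_c^\infty$ be even, with integral $1$ and vanishing moments of orders $1,\dots,q-1$. Put $\zeta_\eps=\eps^{-d}\zeta(\cdot/\eps)$. On $\mathcal G$, the operator $\varphi\mapsto\zeta_\eps*(\varphi\nu)$ has norm at most $C\eps^{-d-3m}\Theta_L\le CL^{-a/2}$ on $C^{2m}$. For $L$ large, a Neumann series gives an $\F_{\Omega^c}$-measurable function $\varpi$ such that
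\[
\varpi=1-\zeta_\eps*(\varpi\nu),\qquad\|\varpi-1\|_{C^{2m}}\le CL^{-a/2}.
\]
For any smooth $\varphi$ supported in $\supp V$,
\[
\gamma_L(\varpi\varphi)-\int\varphi=\nu(\varpi\varphi)+\int(\varpi-1)\varphi=\nu\big(\varpi\,(\varphi-\zeta_\eps*\varphi)\big)=O\big(L^{-d}\|\varphi\|_{C^{m+q}}\big).
\]
We apply this to $\varphi(y)=V(y)\cdot\nabla g(y-x)$ with $x\in K$, whose integral is $-f(x)$. It gives, on $\mathcal G$,
\[
|X_{\Omega,L}(f)+T(\varpi V)|\le CL^{-d-s/2}N_\Omega .
\]
The right side has $L^2$ norm $O(L^{-s/2})$.

It remains to treat $T((\varpi-1)V)$. Expand $\chi(\varpi-1)$ in the real trigonometric system $(\mathrm e_j)_{j\in\ZZ^d}$ of a large cube. Then $(\varpi-1)V=\sum_jc_j\mathrm e_jV$, where the $c_j$ are $\F_{\Omega^c}$-measurable and $|c_j|\le CL^{-a/2}(1+|j|)^{-2m}$. These coefficients can be taken out of the conditional expectation. By \eqref{E:WT} and part (i),
\[
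\big\|1_{\mathcal G}[T((\varpi-1)V)]_\Omega\big\|_2\le CL^{-a/2}\sum_j(1+|j|)^{-2m}\|W_L(\mathrm e_jV)\|_2\le CL^{-a/2}\sum_j(1+|j|)^{-m}.
\]
This proves \eqref{E:goal} and Proposition~\ref{P:force}.\qed

\subsection{An information inequality}

In this section $\Delta$ is a nonempty bounded open set and $f\in C^\infty(\RRd)$. We set
\[
X_R=X_{R\Delta,R}(f),\qquad Y_R=[X_R]_{R\Delta},\qquad v_-=\Capa(\Delta,f)/\beta .
\]

\begin{prop}\label{P:insertion}
There exists $\eps_R\to0$ such that the following holds for every measurable function $\Phi(t)=\Phi(t,\gamma_{(R\Delta)^c})$ of $t\in\RR$ and of the exterior.
\begin{enumerate}
\item If $\Phi$ and its first two derivatives in $t$ are bounded by $M$, then
\[
\sqrt{v_-}\;|E\Phi'(X_R)|\le\|\Phi(X_R)\|_2+M\eps_R .
\]
\item If $|\Phi|\le1$, then for every $j\in\ZZ$,
\[
|E\Phi(N_{R\Delta}+j)-E\Phi(N_{R\Delta})|\le C|j|R^{-s/2}+\eps_R .
\]
\end{enumerate}
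\end{prop}

We first construct on the torus a random variable $I$ which is dual to the deletion of one point. Fix $w\in C_c^\infty(\Delta)$ and a truncation level $b\ge e$, and let $w_R=R^{s/2-d}w(\cdot/R)$. For a configuration $\eta$ on the torus, define
\[
\kappa(x,\eta)=\min\big(1,be^{\beta\phi(x,\eta)}\big),\qquad\lambda(x,\eta)=\kappa(x,\eta)e^{-\beta\phi(x,\eta)}=\min\big(e^{-\beta\phi(x,\eta)},b\big),
\]
\[
\bar\lambda(\eta)=\frac1n\int_{\Lambda_n}\lambda(x,\eta)dx,\qquad\theta(\eta)=\min(1,b\bar\lambda(\eta)),\qquad\alpha(\eta)=\frac{\theta(\eta)}{\bar\lambda(\eta)}\int w_R\,\lambda(\cdot,\eta).
\]
Note that $|\alpha|\le b^2\|w_R\|_{L^1}$. Set
\[
J(x,\eta)=\kappa(x,\eta)\Big(\theta(\eta)w_R(x)-\frac{\alpha(\eta)}n\Big).
\]
By construction,
\begin{equation}\label{E:centred}
\int_{\Lambda_n}J(x,\eta)e^{-\beta\phi(x,\eta)}dx=0 .
\end{equation}
Finally let
\[
J_i=J(x_i,\gamma\setminus x_i),\qquad I=\sum_iJ_i,\qquad\mu=R^{-d}\theta(\gamma)\sum_i\kappa(x_i,\gamma\setminus x_i)\,\delta_{x_i/R}.
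\]
We write $o_n(1)$ for a quantity which tends to $0$ as $n\to\infty$, everything else being fixed.

\begin{lem}\label{L:score}
The following statements hold, with $C$ independent of $b$.
\begin{enumerate}
\item For every bounded local function $\Psi$,
\[
E_n(I\Psi)=R^{s/2}E_n\int w(x)\big(\Psi(\gamma)-\Psi(\gamma\setminus Rx)\big)\mu(dx)+o_n(1).
\]
\item $0\le\mu\le\gamma_R$, and $E_n(\gamma_R-\mu)(\Delta)\le C/\log b$ for $n$ large.
\item $\limsup_{R\to\infty}\limsup_{n\to\infty}E_nI^2\le\beta\En(w)+C/\log b$.
\end{enumerate}
\end{lem}

We deduce the proposition first, and prove the lemma afterwards.

\begin{proof}[Proof of Proposition \ref{P:insertion}]
Assume first that $\Phi$ is local in $\gamma$. For (i), take $\Psi=\Phi(X_R)$. Deleting the point $Rx$ lowers $X_R$ by $R^{-s/2}f(x)$. By Taylor's formula,
\[
E_n(I\Psi)=E_n\big(\Phi'(X_R)\mu(wf)\big)+O(MR^{-s/2})+o_n(1).
\]
By Lemma~\ref{L:score}(ii) and Proposition~\ref{P:locallaw},
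\begin{equation}\label{E:mu}
E_n\Big|\mu(wf)-\int wf\Big|\le\frac C{\log b}+CR^{-a}.
\end{equation}
Apply the Cauchy--Schwarz inequality to $E_n(I\Psi)$ and let $n\to\infty$. Then let $b$ tend to infinity slowly enough with $R$. We obtain
\[
\Big|\int wf\Big|\,|E\Phi'(X_R)|\le\sqrt{\beta\En(w)}\,\|\Phi(X_R)\|_2+M\,o(1),
\]
where $o(1)$ does not depend on $\Phi$. Part (i) follows by taking $w$ nearly optimal in \eqref{E:cap}.

For (ii), choose $w$ with $\int w=1$ and take $\Psi=\Phi(N_{R\Delta}+l)$. Then
\[
R^{s/2}\big|E_n\big(\mu(w)\,(\Phi(N_{R\Delta}+l)-\Phi(N_{R\Delta}+l-1))\big)\big|\le(E_nI^2)^{1/2}+o_n(1).
\]
We sum over $|j|$ consecutive values of $l$. Only then do we replace $\mu(w)$ by $1$, using \eqref{E:mu} with $f=1$. The limits are taken as before.

For a general $\Phi$, replace $\Phi(t)$ by its expectation under a regular conditional law given $\F_{\Lambda_p\setminus R\Delta}$. This preserves the bounds on $\Phi$ and its derivatives. Let $p\to\infty$ and use the martingale convergence theorem. In case (i), the convergence of $\Phi$ and $\Phi'$ is locally uniform in $t$ by equicontinuity.
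\end{proof}

\begin{proof}[Proof of Lemma \ref{L:score}]
Let $\bar g=\min(1,|g_n|)$. By \eqref{E:gn}, $\bar g(z)\le C(1+|z|)^{-s}$ on $\Lambda_n$, so $\frac1n\int_{\Lambda_n}\bar g=o_n(1)$. Adding a point $y$ to $\eta$ changes $\kappa(x,\eta)$ by at most $C\bar g(x-y)$, and $\lambda(x,\eta)$ by at most $Cb\,\bar g(x-y)$. Hence it changes $\bar\lambda$, $\theta$ and $\theta/\bar\lambda$ by $o_n(1)$, uniformly in $\eta$ and $y$.

\emph{(i)} By \eqref{E:centred}, $J_i$ has conditional mean zero given $\gamma\setminus x_i$. Therefore
\[
E_n(I\Psi)=\sum_iE_n\big(J_i\,(\Psi(\gamma)-\Psi(\gamma\setminus x_i))\big).
\]
Only the points in a fixed bounded set contribute. So, up to $o_n(1)$, we may drop $\alpha/n$ and replace $\theta(\gamma\setminus x_i)$ by $\theta(\gamma)$.

\emph{(ii)} By translation invariance, the expectation is at most the volume of $\Delta$ times
\[
\P_n\big(\beta\phi^!(x_1)<-\log b\big)+\P_n\big(\bar\lambda(\gamma)<1/b\big).
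\]
Jensen's inequality gives $\bar\lambda(\gamma)\ge\exp(-\frac\beta n\int_{\Lambda_n}|\phi(\cdot,\gamma)|)$. We conclude by Lemma~\ref{L:energy}(ii) and Markov's inequality.

\emph{(iii)} The diagonal terms satisfy $\sum_iE_nJ_i^2\le2\int w_R^2+o_n(1)=CR^{s-d}+o_n(1)$. For the others, let $\eta=\gamma\setminus\{x_1,x_2\}$ and $J_i^0=J(x_i,\eta)$ for $i=1,2$. As $J_2^0$ does not depend on $x_1$, we have $E_n(J_1J_2^0)=0$, and likewise $E_n(J_1^0J_2)=0$. Thus
\begin{equation}\label{E:offdiag}
\sum_{i\ne j}E_n(J_iJ_j)=n(n-1)E_n\big((J_1-J_1^0)(J_2-J_2^0)\big)-n(n-1)E_n(J_1^0J_2^0).
\end{equation}

\emph{First term of \eqref{E:offdiag}.} We view it as a sum over ordered pairs of points. If $x_1,x_2\in R\Delta$, then $|J_i-J_i^0|\le C|w_R(x_i)|\bar g(x_1-x_2)+o_n(1)$. Cut $R\Delta$ into unit cubes and use the second moment bound of Proposition~\ref{P:locallaw}. These pairs contribute at most
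\[
CR^{s-d}\int_{B_{CR}}(1+|z|)^{-2s}dz+o_n(1),
\]
and the first part tends to $0$ as $R\to\infty$.

The other pairs contribute $o_n(1)$. To see this, allow constants to depend on $R$ and $b$. Then $|J_i-J_i^0|\le C$ if $x_i\in R\Delta$, and $|J_i-J_i^0|\le C/n$ otherwise. If $x_2$ is at distance at least $r$ from both $R\Delta$ and $x_1$, the bound on $|J_1-J_1^0|$ improves by a factor $r^{-s}+o_n(1)$. By symmetry we may assume $x_2\notin R\Delta$. The expected number of pairs which violate the distance condition is $O(1)$ when $x_1\in R\Delta$, and $O(n)$ when $x_1\notin R\Delta$. So the total is at most $Cr^{-s}+o_n(1)$, and $r$ is arbitrary.

\emph{Second term of \eqref{E:offdiag}.} By \eqref{E:centred}, $E_n(J_1^0J_2^0e^{\beta g_n(x_1-x_2)})=0$. The second term, with its sign, is therefore
\[
\frac{n-1}n\,\frac{Z_{n,n-2}}{Z_{n,n}}\,E_{\P_{n,n-2}}\iint\Big(\theta w_R(x)-\frac\alpha n\Big)\Big(\theta w_R(y)-\frac\alpha n\Big)\lambda(x)\lambda(y)\big(1-e^{-\beta g_n(x-y)}\big)dxdy .
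\]
The prefactor is at most $1$, $\lambda\le b$, and $|1-e^{-\beta g_n}|\le C\bar g$. So the terms containing $\alpha$ are $o_n(1)$. Let $\zeta\in C_c^\infty(B_2)$ take values in $[0,1]$ and equal $1$ on $B_1$. Split the remaining integral with the factor $\zeta((x-y)/(\delta R))$. The part near the diagonal is at most $Cb^2\delta^{d-s}$. The other part, written again under $\P_n$, is
\[
E_n\sum_{i\ne j}\theta^2\kappa(x_i)\kappa(x_j)\,w_R(x_i)w_R(x_j)\Big(1-\zeta\Big(\frac{x_i-x_j}{\delta R}\Big)\Big)\big(e^{\beta g_n(x_i-x_j)}-1\big),
\]
where $\theta$ and $\kappa$ are evaluated at $\gamma\setminus\{x_i,x_j\}$. In this sum $g_n(x_i-x_j)=O((\delta R)^{-s})$. Up to an error which vanishes as $n\to\infty$ and then $R\to\infty$, the expression equals
\[
\beta E_n\iint k_\delta\,d\mu\,d\mu,\qquad k_\delta(x,y)=w(x)w(y)g(x-y)\Big(1-\zeta\Big(\frac{x-y}\delta\Big)\Big).
\]
Take $\chi\ge0$ equal to $1$ on $\Delta$ in the definition of $\Theta_R$. Then $\sup_x\int|k_\delta(x,y)|\gamma_R(dy)\le C+C_\delta\Theta_R$. By (ii) and Proposition~\ref{P:locallaw}, replacing $\mu$ by $\gamma_R$ costs at most $C/\log b+C_\delta R^{-a}$. Replacing then $\gamma_R$ by the Lebesgue measure costs at most $C_\delta R^{-a}$. Finally $\iint k_\delta\to\En(w)$ as $\delta\to0$, which concludes the proof.
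\end{proof}

We shall use the truncation $\tau_M(y)=M\tanh(y/M)$, for which
\begin{equation}\label{E:tau}
|\tau_M(y)|\le|y|,\qquad\tau_M'(y)\ge1-y^2/M^2,\qquad|\tau_M(y)-y|\le y^2/M .
\end{equation}

\begin{cor}\label{C:lower}
We have $\liminf_{R\to\infty}\|Y_R\|_2^2\ge v_-$.
\end{cor}

\begin{proof}
Call $v$ the lower limit, and assume it is finite. Apply Proposition~\ref{P:insertion}(i) to $\Phi(t)=\tau_M(t-E(X_R\mid\F_{(R\Delta)^c}))$. By \eqref{E:tau} we get $\sqrt{v_-}\,(1-v/M^2)\le\sqrt v$. Let $M\to\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{T:main}}

The lower bound is Corollary~\ref{C:lower} with $f=1$. For the upper bound we may assume $\Delta\subset B_1$. We combine measurements at several scales, so that their total potential is almost constant on $R\Delta$.

Let $V$ be a smooth nonzero radial field, pointing outward and supported in $\{3<|y|<4\}$, and let $f=g*\dive V$. Then $f(0)=-\int V\cdot\nabla g>0$, and we normalize $V$ so that $f(0)=1$. The function $f$ is radial. Along a line through the origin, it extends holomorphically to the complex disc of radius $3$. Hence
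\[
f(x)=1+\sum_{j\ge1}a_j|x|^{2j}\quad\text{on }B_1,\qquad|a_j|\le C4^{-j}.
\]

Let $P$ be a polynomial of degree at most $p$. The Markov brothers' inequality states that $\sup_{[0,1]}|P'|\le2p^2\sup_{[0,1]}|P|$. It implies
\[
|P(0)|\le2\sup\{|P(t)|:(2p)^{-2}\le t\le1\}.
\]
By duality and Carath\'eodory's theorem, there are at most $p+2$ numbers $r_i\in[1,2p]$ and coefficients $c_i$ such that
\[
\sum_i|c_i|\le2,\qquad\sum_ic_i=1,\qquad\sum_ic_ir_i^{-2j}=0\quad\text{for }1\le j\le p .
\]
Consequently $|\sum_ic_if(x/r_i)-1|\le C4^{-p}$ on $B_1$. Choose $p=\lceil d\log R\rceil$, and set $\Omega=R\Delta$ and $L_i=r_iR$. Then
\[
\Big|N_\Omega-\sum_ic_iL_i^{s/2}X_{\Omega,L_i}(f)\Big|\le CR^{-d}N_\Omega,
\]
and the right side is bounded in $L^2$. Proposition~\ref{P:force}, with $K=\overline{B_1}$, gives $\|[X_{\Omega,L_i}(f)]_\Omega\|_2\le C$ for all $i$ when $R$ is large. Therefore $\|\Err_{R\Delta}\|_2\le C(pR)^{s/2}$.\qed

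\subsection{Gaussian limits}

\subsubsection{Near equality in the information inequality}

Let $\Delta$ be a nonempty bounded open set, let $V\in C_c^\infty(\RRd\setminus\overline\Delta,\RRd)$ and let $f=g*\dive V$. We keep the notations $X_R$, $Y_R$ and $v_-$, and we set $v_+=\En(\dive V)/\beta$. By \eqref{E:cap},
\begin{equation}\label{E:gap}
\beta(v_+-v_-)=\inf_{w\in C_c^\infty(\Delta)}\En(w-\dive V)\ge0 .
\end{equation}
Let $\mathcal N$ denote a standard Gaussian variable.

\begin{lem}\label{L:stein}
Assume $v_->0$. Then $\limsup_R\|Y_R-W_R(V)\|_2^2\le v_+-v_-$. Moreover, for every bounded smooth $1$-Lipschitz function $u$,
\[
\limsup_{R\to\infty}E\Big|E\big(u(Y_R)\mid\F_{(R\Delta)^c}\big)-Eu(\sqrt{v_-}\,\mathcal N)\Big|\le2\sqrt{v_+-v_-}.
\]
\end{lem}

\begin{proof}
Write $W=W_R(V)$. By Proposition~\ref{P:force}, $Y_R-[W]_{R\Delta}\to0$ in $L^2$ and
\[
\|[W]_{R\Delta}\|_2^2+\|W-[W]_{R\Delta}\|_2^2=\|W\|_2^2\le v_++o(1).
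\]
With Corollary~\ref{C:lower} this gives the first claim. It also gives $\|Y_R\|_2^2\le v_++o(1)$.

Stein's equation $v_-\varphi'(y)-y\varphi(y)=u(y)-Eu(\sqrt{v_-}\mathcal N)$ has a solution with $|\varphi|\le2$ and with $\varphi',\varphi''$ bounded; this is \cite[Lemma 2.4]{CGS} after scaling. The quantity to be estimated can be written as
\[
e_R=E\big(\varsigma\,(v_-\varphi'(Y_R)-Y_R\varphi(Y_R))\big)
\]
for some $\F_{(R\Delta)^c}$-measurable sign $\varsigma$. For $t>0$, apply Proposition~\ref{P:insertion}(i) to the function $\tau_M+t\varsigma\varphi$, translated by the conditional mean of $X_R$. We get
\[
v_-\big(2E\Phi'(X_R)-1\big)\le v_-\big(E\Phi'(X_R)\big)^2\le E\big(\tau_M(Y_R)+t\varsigma\varphi(Y_R)\big)^2+o(1).
\]
Expanding both sides and using \eqref{E:tau},
\[
2t\,e_R\le v_+-v_-+4t^2+O(1/M)+o(1).
\]
Let $R\to\infty$, then $M\to\infty$, and optimize over $t$.
\end{proof}

\subsubsection{Proof of Theorem \ref{T:local}}

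Now $s=d-2$, so that $-\dive\nabla g=c_d\delta_0$. For $F\in C_c^\infty(\RRd)$ let $V_F=-c_d^{-1}\nabla F$. Then
\[
g*\dive V_F=F,\qquad\En(\dive V_F)=\D(F):=c_d^{-1}\int|\nabla F|^2 .
\]
If $F$ is locally constant near $\overline\Delta$, then $V_F$ is supported outside $\overline\Delta$.

Let $\dot H^1$ be the completion of $C_c^\infty(\RRd)$ for $\D$. In this space, the orthogonal complement of $\{g*w:w\in C_c^\infty(\Delta)\}$ consists of the functions vanishing on $\Delta$. Hence $\Capa(\Delta)$ is the minimum of $\D$ among the functions equal to $1$ on $\Delta$, and it is attained at the equilibrium potential $g*\mu_\Delta$. As the boundary is Lipschitz, the functions of $\dot H^1$ vanishing on $\Delta$ are limits of functions in $C_c^\infty(\RRd\setminus\overline\Delta)$. So for every $\delta>0$ there is $F\in C_c^\infty(\RRd)$ such that
\begin{equation}\label{E:F}
F=1\text{ near }\overline\Delta,\qquad\D(F)-\Capa(\Delta)=\D(F-g*\mu_\Delta)\le\delta .
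\end{equation}

With $V=V_F$ we have $Y_R=R^{-s/2}\Err_{R\Delta}$ and $v_-=\Capa(\Delta)/\beta$. Neither depends on $F$, while $v_+-v_-\le\delta/\beta$. Proposition~\ref{P:force} and Corollary~\ref{C:lower} give $\|Y_R\|_2^2\to v_-$. By Lemma~\ref{L:stein}, the conditional law of $Y_R$ converges weakly, in probability, to that of $\sqrt{v_-}\mathcal N$.

It remains to pass to total variation. Let $\pi$ be the conditional law of $N_{R\Delta}$, and let $\pi'$ be the Gaussian weights in the statement. Proposition~\ref{P:insertion}(ii) gives
\[
E\|\pi-\pi(\cdot+j)\|_{\ell^1}\le C|j|R^{-s/2}+\eps_R .
\]
Divide $\ZZ$ into blocks of length $\ell=\lceil\delta R^{s/2}\rceil$, starting from $\lfloor M_R\rfloor$. Let $\bar\pi$ and $\bar\pi'$ be obtained by averaging on each block. Then
\[
E\|\pi-\bar\pi\|_{\ell^1}\le\frac1\ell\sum_{|j|<\ell}E\|\pi-\pi(\cdot+j)\|_{\ell^1}\le C\delta+o(1),
\]
and also $\|\pi'-\bar\pi'\|_{\ell^1}\le C\delta+o(1)$. For fixed $\delta$, weak convergence gives $E\|\bar\pi-\bar\pi'\|_{\ell^1}\to0$. We conclude by letting $\delta\to0$.\qed

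\subsubsection{Proof of Theorem \ref{T:GFF}}

We first show that, for every nonzero $F\in C_c^\infty(\RRd)$,
\begin{equation}\label{E:WCLT}
W_R(V_F)\longrightarrow\sqrt{\D(F)/\beta}\;\mathcal N\quad\text{in law}.
\end{equation}
For this we apply Lemma~\ref{L:stein} to a union of small balls. Let $\delta<1/6$ and $\eps<1$. Let $\Delta'$ be the union of the balls of radius $\delta\eps$ centred at the points $z\in\eps\ZZ^d$ within distance $1$ of $\supp F$. With $\zeta\in C_c^\infty(B_3)$ equal to $1$ on $B_2$, put
\[
F'(x)=F(x)+\sum_z\zeta\Big(\frac{x-z}{\delta\eps}\Big)\big(F(z)-F(x)\big).
\]
This function is locally constant near $\overline{\Delta'}$. The gradient of $F'-F$ is bounded and is supported in a set of volume $C\delta^d$. So $\D(F'-F)\le C\delta^d$, uniformly in $\eps$.

Let $\vartheta$ be smooth, $\ZZ^d$-periodic, of mean $1$ and supported in $\ZZ^d+B_\delta$. Then $w=\vartheta(\cdot/\eps)\dive V_F$ belongs to $C_c^\infty(\Delta')$ and converges weakly in $L^2$ to $\dive V_F$ as $\eps\to0$. Convolution by $g$ is compact on $L^2$ of a bounded set, so $\En(w-\dive V_F)\to0$. By \eqref{E:gap}, the pair $(\Delta',V_{F'})$ satisfies $v_+-v_-\le C\delta^d$ for $\eps$ small. In particular $v_->0$ if $\delta$ is small.

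By Proposition~\ref{P:force}(i) and Lemma~\ref{L:stein}, the upper limit of the bounded Lipschitz distance between the two laws in \eqref{E:WCLT} is at most $C\delta^{d/2}$. This proves \eqref{E:WCLT}.

Now choose $F_j$ as in \eqref{E:F} for each $\Delta_j$, and let $t_1,\dots,t_p\in\RR$. By Lemma~\ref{L:stein} and linearity,
\[
\limsup_{R\to\infty}\Big\|R^{-s/2}\sum_jt_j\Err_{R\Delta_j}-W_R\big(V_{\sum_jt_jF_j}\big)\Big\|_2\le C\sqrt\delta .
\]
As $\delta\to0$, $\D(\sum_jt_jF_j)$ tends to $\sum_{i,j}t_it_j\iint g(x-y)\,\mu_{\Delta_i}(dx)\mu_{\Delta_j}(dy)$, which is the variance of $\sum_jt_jh(\mu_{\Delta_j})$. The theorem follows from \eqref{E:WCLT} and the Cram\'er--Wold theorem.\qed

\subsection{Proof of Theorem \ref{T:dichotomy}}

When $d-s$ is not an even integer, exterior sources can approximate any smooth potential in a ball.

\begin{lem}\label{L:Runge}
Assume that $d-s$ is not an even integer, and let $B$ be a closed ball. Then the functions $g*\dive V$, with $V\in C_c^\infty(\RRd\setminus B,\RRd)$, are dense in $C^m(B)$.
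\end{lem}

\begin{proof}
By the Hahn--Banach theorem, it is enough to show that a distribution $\nu$ supported in $B$ and vanishing on these functions is zero. The assumption means that $\nabla(g*\nu)=0$ outside $B$. As $g*\nu$ tends to $0$ at infinity, it is supported in $B$. So both $\hat\nu$ and $|k|^{s-d}\hat\nu$ are restrictions of entire functions. If $\nu\ne0$, their lowest order terms at $0$ are nonzero homogeneous polynomials $P$ and $Q$ with $P=|k|^{d-s}Q$. Comparing degrees shows that $d-s$ is an integer, and changing $k$ into $-k$ shows that it is even.
\end{proof}

Let $\Sp$ be the spectral measure of $\P$, defined by $\Var\gamma(\varphi)=\int|\hat\varphi|^2d\Sp$. As in Lemma~\ref{L:energy}, $\Sp(B_r)\le Cr^d$ for $r\ge1$. For $R\ge1$ set
\[
u(R)=R^{2d-s}\Sp(B_{1/R}),\qquad\bar u(R)=1+\sup_{1\le r\le R}u(r).
\]
Then $\Sp(B_{r/R})\le C\bar u(R)(r/R)^{2d-s}$ for all $r\ge1$. Summing over dyadic shells gives, for $\varphi$ supported in a fixed ball,
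\begin{equation}\label{E:ubar}
\Var\gamma(\varphi_R)=R^{2d}\int|\hat\varphi(Rk)|^2\Sp(dk)\le C\,\bar u(R)\,R^s\|\varphi\|_{C^m}^2 .
\end{equation}

Assume that $u$ is bounded. Then \eqref{E:ubar} gives (i). By Corollary~\ref{C:lower}, the numerator in (ii) is at least $cR_j^s$, so (ii) fails. Moreover $|\hat1_{B_1}(k)|^2\le C(1+|k|)^{-d-1}$, whence
\[
\Var N_{B_R}\le CR^s\sum_{1\le2^j\le R}2^{j(d-1-s)}+CR^{d-1}.
\]
Together with the lower bound of Theorem~\ref{T:main}, this gives the stated estimates on $\Var N_{B_R}$.

Assume now that $u$ is unbounded, and choose $R_j\to\infty$ with $u(R_j)\ge\bar u(R_j)/2$. Fix $f\in C_c^\infty(B_1)$ with $|\hat f|\ge1$ on $B_1$. Then
\begin{equation}\label{E:large}
\Var\gamma(f_{R_j})\ge\tfrac12\bar u(R_j)R_j^s,
\end{equation}
so (i) fails. Let $K\ge1$ and $\delta>0$. By Lemma~\ref{L:Runge}, there is $V$ supported outside $\overline{B_{2K}}$ such that $f'=g*\dive V$ satisfies $\|f-f'\|_{C^m(B_{2K})}\le\delta$. Take $\chi\in C_c^\infty(B_{2K})$ equal to $1$ on $B_K$, and put $\varphi=\chi(f-f')$ and $\Omega=B_{KR}$. The variable
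\[
\gamma(f_R)-R^{s/2}X_{\Omega,R}(f')-\gamma(\varphi_R)
\]
depends only on the points outside $\Omega$. By Proposition~\ref{P:force} and \eqref{E:ubar}, for $R$ large,
\[
E\Var\big(\gamma(f_R)\mid\F_{\Omega^c}\big)\le C_VR^s+C_K\,\delta^2\,\bar u(R)R^s .
\]
We take $R=R_j$, divide by $\Var\gamma(f_{R_j})$ and use \eqref{E:large}. Letting $j\to\infty$ and then $\delta\to0$ proves (ii).\qed

\end{document}
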